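\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lem}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\DC}{{\rm DC}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\id}{{\rm id}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{The Critical Regularity of the KAM Theorem\\ for Mechanical Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox[c]{4.5in}
{\small We determine how smooth a small potential $V$ on $\T^n$, $n\ge2$, must be for most invariant tori of $\frac12|p|^2+V(x)$ to survive. If $r>3n/2$, the KAM tori fill a proportion of phase space that tends to one as $\|V\|_{C^r}\to0$. If $r<3n/2$, there are arbitrarily $C^r$-small potentials whose invariant Lagrangian graphs fill an arbitrarily small proportion. The critical exponent is therefore lower than the classical value $2n$, which is optimal for a torus with prescribed rotation vector.}
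\end{center}

\section{Introduction}

KAM theory asserts that a small and sufficiently smooth perturbation of a non-degenerate integrable system leaves most of its invariant tori in place. How much smoothness is needed has been asked ever since Moser \cite{Moser} removed the analyticity assumption. For a system with $n$ degrees of freedom and a \emph{single} torus the answer is known. A torus with a good Diophantine rotation vector survives $C^r$-small perturbations when $r>2n$, see Salamon \cite{Salamon}. A torus with any prescribed rotation vector can be destroyed when $r<2n$, as shown by Herman \cite{Herman83} in the corresponding problem for twist maps of the annulus, and by Cheng and Wang \cite{CW} in general.

For the family of \emph{all} tori a wide gap has remained. P\"oschel \cite{Poschel} proved that a set of large measure survives when $r>3n-1$, and Bounemoura \cite{Bounemoura} lowered this to $r>2n$. The counterexamples above do not show that $2n$ is optimal here, because they are tailored to one rotation vector. Herman's construction of twist maps with no invariant Lagrangian graph \cite{Herman90} reaches only $r<n+1$, in terms of generating functions on $\T^{n-1}$. To our knowledge, it was not known for any $r<2n$ whether a $C^r$-small potential must leave even one torus.

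In this paper we find the critical exponent for mechanical Hamiltonians: it is $3n/2$. We rely on the variational point of view of Fathi, Giuliani and Sorrentino \cite{FGS}, who observed that, since orbits on an invariant Lagrangian graph minimize the action, a KAM torus is globally determined by its rotation vector. Minimality gives the obstruction below $3n/2$. Above $3n/2$, uniqueness lets us assemble tori constructed one at a time into a bi-Lipschitz family. Averaging over this family, we gain $n/2$ derivatives.

Section \ref{setting} contains the definitions and the statements. Section \ref{destruction} treats $r<3n/2$. In Section \ref{families} we study families of KAM tori and prove the main new estimate, a square-root cancellation for time averages. In Section \ref{persistence} we treat $r>3n/2$ and compare the result with earlier ones. The Appendix contains the version of Kolmogorov's scheme that we use.

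\section{Setting and main results}\label{setting}

Let $n\ge2$ and $\T^n=\R^n/\Z^n$. For $V\in C^2(\T^n)$ we consider
$$H_V(x,p)=\tfrac12|p|^2+V(x),\qquad (x,p)\in\T^n\times\R^n .$$
For non-integer $r$, $C^r$ is the H\"older class. We fix a closed ball $B\subset\R^n$ centered at the origin and put $D=\T^n\times B$. Lebesgue measure is denoted by $|\cdot|$.

\begin{Def}
A \emph{Lagrangian graph} is a set $\{p=P(x)\}$, where $P:\T^n\to\R^n$ is Lipschitz and locally a gradient. It is \emph{invariant} if the flow of $H_V$ preserves it.
\end{Def}

\begin{Def}
An invariant Lagrangian graph of class $C^1$ is a \emph{KAM torus with rotation vector} $\omega\in\R^n$ if its orbits project to the curves $t\mapsto\f(\theta+t\omega)$, where $\f$ is a $C^1$ diffeomorphism of $\T^n$ homotopic to the identity.
\end{Def}

\noindent{\bf Main Result.} {\it Let $\e>0$.
\begin{itemize}
\item[{\rm(i)}] If $r>3n/2$, there is $\delta>0$ such that, whenever $\|V\|_{C^r}\le\delta$, the KAM tori of $H_V$ cover $D$ up to a set of measure at most $\e$.
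\item[{\rm(ii)}] If $r<3n/2$, there is $V\in C^\infty(\T^n)$ with $\|V\|_{C^r}\le\e$ such that all the invariant Lagrangian graphs of $H_V$ meet $D$ inside a set of measure at most $\e$.
\end{itemize}}
\noindent[Theorem \ref{thmKAM}, Section \ref{persistence}, and Theorem \ref{thmdestroy}, Section \ref{destruction}]

\begin{Cor}
If $3n/2<r<2n$, the total destruction of invariant tori by $C^r$-small potentials is impossible.
\end{Cor}

We shall use the following special case of \cite[Corollary 2.6]{FGS}.

\medskip
\noindent{\bf Uniqueness Theorem.} {\it If $V$ is smooth, $H_V$ has at most one KAM torus with any given rotation vector.}
\medskip

The exponent can be guessed from Chirikov's overlap criterion \cite{Chirikov}. The Fourier coefficient $V_k$ opens a resonant zone of width about $|V_k|^{1/2}$. By the Parseval and H\"older inequalities,
$$\sum_{N\le|k|\le2N}|V_k|^{1/2}\le C\,N^{3n/4-r/2}\,\|V\|_{C^r}^{1/2}.$$
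So for $r>3n/2$ the zones have small total measure, although a given rotation vector may lie in one of them. This is only a first order heuristic. In the actual problem the Fourier coefficients must be taken along deformed tori, which depend on the rotation vector in a rough way.

\section{Minimizing orbits and Lagrangian graphs}\label{destruction}

Let $\cM(V)$ be the closed set of initial conditions whose trajectory $x(t)$ satisfies
\begin{equation}\label{index}
\int_\R\Delta V(x(t))\,\zeta(t)^2\,dt\le n\int_\R\dot\zeta(t)^2\,dt
\end{equation}
for every compactly supported Lipschitz function $\zeta$. The next lemma is the calibration argument of \cite[Lemma 3.1]{FGS}. Using minimality to exclude invariant tori is the principle of converse KAM theory, see \cite{MMS}.

\begin{Lem}\label{calib}
Every invariant Lagrangian graph is contained in $\cM(V)$.
\end{Lem}

\begin{proof}
Where $P$ is differentiable, $DP$ is symmetric and invariance gives $DP\,P=-\nabla V$. Hence $\frac12|P|^2+V$ equals a constant $E$. Along any Lipschitz curve $\gamma$ in $\R^n$ we then have
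$$\tfrac12|\dot\gamma|^2-V(\gamma)+E\ge P(\gamma)\cdot\dot\gamma ,$$
with equality along the trajectories on the graph. The right-hand side is a total derivative, so these trajectories minimize the action with fixed endpoints. Summing the second variations in the directions $\zeta e_1,\dots,\zeta e_n$ gives \eqref{index}.
\end{proof}

Part (ii) of the Main Result follows from this lemma and the next theorem. The potentials are random, and the motion is in the regime of stochastic acceleration \cite{KP}.

\begin{Teo}\label{thmdestroy}
If $0\le r<3n/2$, there are $V_N\in C^\infty(\T^n)$ such that $\|V_N\|_{C^r}\to0$ and $|\cM(V_N)\cap D|\to0$ as $N\to\infty$.
\end{Teo}

\begin{proof}
Fix $q\in(2r/3,n)$. For a large integer $N$ put
$$M=\lfloor N^q\rfloor,\qquad\Lambda=\lceil\log N\rceil,\qquad a=\Lambda M^{-3/2}.$$
Let $h=1/(32n)$, and let $\beta\ge0$ be a non-zero smooth radial function supported in the ball of radius $h$. Set
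$$U(X)=a\sum_{i\in\Z^n}\xi_i\,\beta(X-i-y_i),$$
where $\xi_i$ is uniform in $\{-1,1\}$ and $y_i$ is uniform in $[2h,1-2h]^n$. The term of index $i$ is supported in the interior of the cell $i+[0,1]^n$. In the \emph{free model} all these variables are independent. In the \emph{periodic model} they are independent for $i\in\{0,\dots,N-1\}^n$ and are repeated periodically.

In the periodic model, $V(x)=U(Nx)$ is a potential on $\T^n$ with $\|V\|_{C^r}\le CaN^r\to0$. If $x(t)$ is a trajectory of $H_V$, then $X(t)=Nx(t/N)$ solves $\ddot X=-\nabla U(X)$ with the same initial velocity. Condition \eqref{index} is equivalent to the same condition for $U$ and $X$. It suffices to show that $\E|\cM(V)\cap D|\to0$.

Fix an initial condition $(x,p)\in D$ such that no coordinate of $p$ vanishes. By symmetry we may assume $p_1>0$. Constants may depend on $p$. Until the last step we work in the free model, with $X(0)=Nx$.

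\smallskip
\emph{Step 1: layers.} During a time $O(\Lambda M)$ the velocity changes by $O(a\Lambda M)=o(1)$, for every realization. Let $m_0=\lceil X_1(0)\rceil$, and for $0\le m\le\Lambda M$ let $t_m$ be the time at which $X_1=m_0+m$. The position and velocity at time $t_m$ are measurable with respect to the $\sigma$-algebra $\cF_m$ generated by the variables with $i_1<m_0+m$.

Let $l_m$ be the uniform straight motion with these initial data, restricted to the layer $m_0+m\le X_1\le m_0+m+1$. In this layer $X$ is $O(a)$-close to $l_m$, and so
\begin{align}
\dot X(t_{m+1})-\dot X(t_m)&=-\int_{l_m}\nabla U\,dt+O(a^2),\label{kick}\\
\int_{t_m}^{t_{m+1}}\Delta U(X)\,dt&=aD_m+O(a^2),\qquad aD_m:=\int_{l_m}\Delta U\,dt.\label{lap}
\end{align}
The integrals over $l_m$ are $O(a)$ and $\cF_{m+1}$-measurable. They have conditional mean zero given $\cF_m$, because they are linear in the signs of the layer.

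By \eqref{kick} and Doob's inequality, the maximum of $|\dot X-p|$ on $[0,t_{\Lambda M}]$ has expectation $O(a\sqrt{\Lambda M})$. The maximum of $|X(t)-X(0)-tp|$ therefore has expectation $O(\Lambda^{5/2})$. Let $\Sigma$ be the $\Lambda^3$-neighborhood of the segment of length $\Lambda^2M$ that starts at $X(0)$ in the direction $p$. With probability tending to one, $X([0,t_{\Lambda M}])\subset\Sigma$.

\smallskip
\emph{Step 2: variance.} The integral of $\Delta\beta$ along a line is the transverse Laplacian of the integral of $\beta$. So it does not vanish identically on the lines with a given direction. It follows that $\E(D_m^2\mid\cF_m)\ge c>0$ whenever $l_m$ meets a cube $i+[3h,1-3h]^n$. Indeed, the center $i+y_i$ then ranges over a set containing a ball of radius $h$ around a point of $l_m$.

Each coordinate of $X$ moves with almost constant non-zero velocity. While $X$ crosses $\lfloor M/3\rfloor$ consecutive layers, each coordinate thus spends a fraction at most $8h+o(1)$ of the time within distance $4h$ of $\Z$. Since $8nh=1/4$, at least $cM$ of these layers satisfy the lower bound above, for every realization.

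\smallskip
\emph{Step 3: violation of \eqref{index}.} For $0\le\nu<\Lambda$ let
$$\zeta_\nu(t)=\sin\big(\pi(X_1(t)-m_0-\nu M)/M\big)\quad\text{on }[t_{\nu M},t_{(\nu+1)M}],$$
and $\zeta_\nu=0$ elsewhere. Then $\int\dot\zeta_\nu^2\le C/M$, and by \eqref{lap}
$$\int\Delta U(X)\,\zeta_\nu^2\,dt=aZ_\nu+O(a+a^2M),\qquad Z_\nu=\sum_{m=0}^{M-1}\sin^2\Big(\frac{\pi m}M\Big)D_{\nu M+m}.$$
The error is $o(1/M)$. Hence \eqref{index} for $\zeta_\nu$ forces $Z_\nu\le C\sqrt M/\Lambda$.

Given $\cF_{\nu M}$, the variable $Z_\nu$ is a sum of bounded martingale differences. Its mean is zero and its fourth moment is at most $CM^2$. Its variance is at least $cM$, by Step 2 applied to the middle third of the sum. H\"older's inequality shows that the positive part of $Z_\nu$ has conditional mean at least $c\sqrt M$. By the Paley--Zygmund inequality,
$$\mathbb P\big(Z_\nu>c'\sqrt M\mid\cF_{\nu M}\big)\ge c'$$
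for some $c'>0$. For large $N$, the probability that \eqref{index} holds for all of $\zeta_0,\dots,\zeta_{\Lambda-1}$ is therefore at most $(1-c')^\Lambda$, which tends to zero.

\smallskip
\emph{Step 4: the periodic model.} Call $p$ \emph{exceptional} if two distinct cells meeting $\Sigma$ are congruent modulo $N\Z^n$ for some $x$. In that case $p$ makes an angle $O(\Lambda^3/(N|k|))$ with some $k\in\Z^n$ satisfying $0<|k|\le2\Lambda^2M/N$. Summing over $k$, the exceptional $p\in B$ have measure $O(\Lambda^{3n-1}MN^{-n})$, which tends to zero because $q<n$.

If $p$ is not exceptional, the two models can be coupled so that they coincide on $\Sigma$. The probability that $(x,p)\in\cM(V)$ is then bounded by the sum of the two small probabilities found in Steps 1 and 3. Fubini's theorem and dominated convergence give $\E|\cM(V)\cap D|\to0$.
\end{proof}

\section{Families of KAM tori}\label{families}

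In this section all potentials are real trigonometric polynomials. We fix $\tau>n-1$ and $\gamma>0$, and consider the compact set
$$\DC=\{\omega\in B:\ |k\cdot\omega|\ge\gamma|k|^{-\tau}\ \text{ for all }k\in\Z^n\setminus\{0\}\}.$$
We write $\partial_\omega=\omega\cdot\nabla$. The mean over $\T^n$ is denoted by $\langle\cdot\rangle$, and $\|\cdot\|_s$ is the supremum norm on the complex strip $|{\rm Im}\,\theta|<s$.

\begin{Def}
Let $0<s\le1$ and $0<\kappa\le1/20$. An \emph{$(s,\kappa)$-torus} is a KAM torus together with a conjugacy $\f$ that is holomorphic on the strip of width $s$ and satisfies $\|D\f-\Id\|_s\le\kappa$.
\end{Def}

Since momentum equals velocity, the graph $P$ of such a torus satisfies $P\circ\f=\partial_\omega\f$. In the symplectic coordinates $(\theta,I)$ defined by
\begin{equation}\label{coord}
x=\f(\theta),\qquad p=P(x)+D\f(\theta)^{-T}I,
\end{equation}
the Hamiltonian is exactly
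\begin{equation}\label{normal}
H_V={\rm const}+\omega\cdot I+\tfrac12Q(\theta)I\cdot I,\qquad Q=D\f^{-1}D\f^{-T},\qquad\|Q-\Id\|_s\le3\kappa .
\end{equation}

\begin{Lem}\label{correct}
There are $c_0,C_0>0$, depending only on $n,\tau,\gamma$, with the following property. Let $\f$ be an $(s,\kappa)$-torus of $H_V$ with rotation vector $\omega$ and graph $P$. Let $V'$ be another potential, $\omega'\in\DC$, $E\in\R$, and let $\alpha$ be a closed real-analytic $1$-form on $\T^n$. Put
$$e=(V'-V)\circ\f+\omega\cdot\alpha+\tfrac12Q\alpha\cdot\alpha-E,\qquad b=\omega-\omega'+Q\alpha ,$$
and suppose that $\mu:=\|b\|_s+s^{-\tau-1}\|e\|_s\le c_0s^{\tau+1}$. Then $H_{V'}$ has a KAM torus with rotation vector $\omega'$ and conjugacy $\f\circ\psi$, where
\begin{equation}\label{psi}
\begin{gathered}
\|\psi-\id\|_{s/2}\le C_0\mu s^{-\tau},\qquad\|D\psi-\Id\|_{s/2}\le C_0\mu s^{-\tau-1},\\
\|\partial_{\omega'}\psi-\omega'\|_{s/2}\le C_0\mu .
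\end{gathered}
\end{equation}
Its graph $P'$ satisfies
\begin{equation}\label{graphs}
(P'-P)\circ\f\circ\psi=(D\f\circ\psi)\,(\partial_{\omega'}\psi-\omega).
\end{equation}
\end{Lem}

\begin{proof}
Use the coordinates \eqref{coord} and replace $I$ by $I+\alpha(\theta)$. Up to a constant, $H_{V'}$ becomes $e+(\omega'+b)\cdot I+\frac12QI\cdot I$, and Lemma \ref{kolm} applies. Formula \eqref{graphs} follows from $P'\circ\f\circ\psi=\partial_{\omega'}(\f\circ\psi)$.
\end{proof}

The Uniqueness Theorem turns this existence statement into an estimate for tori of unknown origin.

\begin{Lem}\label{near}
Let $\f$ be an $(s,\kappa)$-torus of $H_V$ with rotation vector $\omega$ and graph $P$, where $\kappa$ is small in terms of $n,\tau,\gamma$. Let $\omega'\in\DC$ satisfy $|\omega'-\omega|\le\kappa s^{\tau+1}$. If $P'$ is the graph of any KAM torus of $H_V$ with rotation vector $\omega'$, then
$$\|P'-P-(\omega'-\omega)\|_\infty\le C\kappa\,|\omega'-\omega|,\qquad C=C(n,\tau,\gamma).$$
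\end{Lem}

\begin{proof}
Apply Lemma \ref{correct} with $V'=V$, the constant form $\alpha=\omega'-\omega$, and $E=\omega\cdot\alpha$. Then $b=(Q-\Id)\alpha$ and $e=\frac12Q\alpha\cdot\alpha$, so $\mu\le4\kappa|\alpha|$. By \eqref{psi} and \eqref{graphs}, the resulting torus satisfies the estimate. By the Uniqueness Theorem, its graph is $P'$.
\end{proof}

We come to the main estimate. For a function $f$ on $\T^n$, let $S_Tf(x,p)$ be the integral of $f$ over the time interval $[0,T]$ along the trajectory of $H_V$ starting at $(x,p)$. The trivial bound is $|S_Tf|^2\le T^2\|f\|_\infty^2$. We show that, on average over a family of tori, one factor $T$ can be replaced by nearly $s$, provided that $f$ oscillates faster than the tori do.

\begin{Prop}\label{cancel}
There is $\kappa_0=\kappa_0(n)>0$ such that the following holds. Let $\Omega\subset B$ be compact. Suppose that, for each $\omega\in\Omega$, $H_V$ has an $(s,\kappa_0)$-torus with rotation vector $\omega$ and graph $P_\omega$, and that
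\begin{equation}\label{bilip}
\tfrac12|\omega-\omega'|\le|P_\omega(x)-P_{\omega'}(x)|\le2|\omega-\omega'|\qquad(x\in\T^n,\ \omega,\omega'\in\Omega).
\end{equation}
Let $R\ge7$ and $\ell\ge1$ be integers, and let $f$ be a real trigonometric polynomial whose frequencies satisfy $R^2/s\le|k|\le R^\ell$. Then, for $0<T\le R^\ell$,
$$\int_\Omega\int_{\T^n}|S_Tf(x,P_\omega(x))|^2\,dx\,d\omega\le C\,R\,s\,T\,\|f\|_\infty^2,\qquad C=C(n,B,\ell).$$
\end{Prop}

\begin{proof}
We may assume $\|f\|_\infty=1$, so that $1/s\le R^\ell$. We may also assume $T\ge s$, since otherwise the trivial bound suffices. We cannot integrate by parts on the union of the tori, which may be a Cantor family. We therefore thicken it by an amount adapted to $T$. For $T\ge s$ put
$$\delta=\delta(T)=\frac s{200\,T},\qquad\cU_T=\bigcup_{\omega\in\Omega}\{|p-P_\omega(x)|\le\delta\},\qquad J(T)=\int_{\cU_T}|S_Tf|^2\,dx\,dp .$$
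By the lower bound in \eqref{bilip}, the integral in the statement is at most $2^nJ(T)$. For $s\le T\le Rs$ we have trivially $J(T)\le CT^2\le CRsT$. We shall prove that
\begin{equation}\label{rec}
J(T)\le CR\,J(T/R)+CsT\qquad(Rs<T\le R^\ell).
\end{equation}
Since $T/s\le R^{2\ell}$, at most $2\ell$ applications of \eqref{rec} then give $J(T)\le CRsT$.

\smallskip
\emph{Step 1: the flow near one torus.} Fix $\omega\in\Omega$ and use its coordinates \eqref{coord}. By \eqref{normal}, the equations of motion are
$$\dot\theta=\omega+Q(\theta)I,\qquad\dot I=-\tfrac12\nabla_\theta\big(Q(\theta)I\cdot I\big).$$
Take a real initial angle $\theta$ and a complex initial action $I=\delta Y$ with $|Y|<10$. As long as $|I(t)|\le11\delta$ and $|{\rm Im}\,\theta(t)|\le s/2$, Cauchy's estimate gives $|\dot I|\le C\kappa_0\delta^2/s$. Since $T\delta=s/200$, if $\kappa_0$ is small these two conditions persist for $|t|\le T$, and
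$$I(t)=\delta\big(Y+O(\kappa_0)\big),\qquad\theta(t)=\theta+t\omega+t\delta\big(Y+O(\kappa_0)\big).$$
Using $\|D\f-\Id\|_s\le\kappa_0$, we obtain for the lifted trajectory
$$x(t)=\f(\theta+t\omega)+t\delta\,G_{t,\theta}(Y),\qquad G_{t,\theta}(Y)=Y+O(\kappa_0).$$
These maps are holomorphic in $Y$. Hence, on $|Y|\le7$, the $Y$-derivatives of every order of $G_{t,\theta}$ and of $I(t)/\delta$ are bounded by constants depending only on $n$ and the order. For $\kappa_0$ small we also have $\|DG_{t,\theta}-\Id\|\le1/2$ and $|I(t)-I|\le\delta$ there.

\smallskip
\emph{Step 2: decorrelation.} Fix a smooth function $\chi:\R^n\to[0,1]$ that equals $1$ on $|Y|\le4$ and is supported in $|Y|\le5$. Let $0\le t<t'\le T$ with $t'-t\ge T/R$. Since the flow preserves volume,
$$\int\chi(I/\delta)f(x(t))f(x(t'))\,d\theta\,dI=\int f(\f(\theta))\Big[\int\chi\big(I(-t)/\delta\big)f\big(x(t'-t)\big)\,dI\Big]d\theta .$$
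The cut-off on the right is supported in $|Y|\le6$. Expand the last factor in Fourier series. The mode $k$ gives an oscillatory integral in $Y$ with phase $2\pi(t'-t)\delta\,k\cdot G_{t'-t,\theta}(Y)$. We have
$$|\nabla_Y(k\cdot G_{t'-t,\theta})|\ge|k|/2,\qquad(t'-t)\delta|k|\ge R/200 .$$
By Step 1 and repeated integration by parts, this integral is $O_A(\delta^nR^{-A})$ for every $A$. The Fourier coefficients of $f$ satisfy $\sum|f_k|\le CR^{n\ell}$. Taking $A=(n+2)\ell$, we get
\begin{equation}\label{decor}
\Big|\int\chi(I/\delta)f(x(t))f(x(t'))\,d\theta\,dI\Big|\le C\delta^nR^{-2\ell}\le C\delta^n\,\frac sT .
\end{equation}

Let $\Phi^t$ be the flow, and write $S_Tf=\sum_{m=0}^{R-1}(S_{T/R}f)\circ\Phi^{mT/R}$. Expand the square. To the pairs with $|m-m'|\ge2$ we apply \eqref{decor}. To the others we apply $2|uv|\le u^2+v^2$, together with the fact that $\Phi^{mT/R}$ preserves volume and maps $\{|I|\le5\delta\}$ into $\{|I|\le6\delta\}$. The result is
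\begin{equation}\label{tube}
\int_{|I|\le4\delta}|S_Tf|^2\le3R\int_{|I|\le6\delta}|S_{T/R}f|^2+C\delta^nsT .
\end{equation}

\smallskip
\emph{Step 3: summation.} Let $\{\omega_i\}$ be a maximal $\delta$-separated subset of $\Omega$. It has $O(\delta^{-n})$ elements. Denote by $I_i$ the action coordinate attached to $\omega_i$. By the upper bound in \eqref{bilip}, the tubes $\{|I_i|\le4\delta\}$ cover $\cU_T$. The tubes $\{|I_i|\le6\delta\}$ are contained in $\{|p-P_{\omega_i}(x)|\le7\delta\}$. They lie in $\cU_{T/R}$ because $\delta(T/R)=R\delta\ge7\delta$. By the lower bound in \eqref{bilip}, each point belongs to a bounded number of them. Summing \eqref{tube} over $i$ gives \eqref{rec}.
\end{proof}

\section{Persistence of KAM tori}\label{persistence}

\begin{Teo}\label{thmKAM}
Let $r>3n/2$ and $\e>0$. If $\|V\|_{C^r}$ is small enough, there is a compact set $\Omega\subset B$ of Diophantine vectors with $|B\setminus\Omega|\le\e$ such that $H_V$ has a KAM torus with rotation vector $\omega$ for every $\omega\in\Omega$. These tori cover $D$ up to a set of measure at most $\e$.
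\end{Teo}

\begin{proof}
As in Moser's method, we approximate $V$ by analytic potentials and follow the tori from one approximation to the next.

\smallskip
\emph{Step 1: parameters.} Write $r=3n/2+2\lambda$ with $\lambda>0$. We choose, in this order:
\begin{itemize}
\item a small $\eta\in(0,1/10)$, depending on $n$ and $r$, and $\tau=n-1+\eta$;
\item $\gamma>0$ such that $|B\setminus\DC|\le\e/4$;
\item a large number $N_0$;
\item a small upper bound, at most $1$, for $\|V\|_{C^r}$.
\end{itemize}
The constants $C$ do not depend on $N_0$, $j$, $\omega$ or $V$. In exponents, $O(\eta)$ denotes a quantity bounded by $C(n,r)\eta$. For $j\ge0$ put
$$N_j=N_0^{(1+\eta)^j},\qquad s_j=N_j^{-1-\eta/4},\qquad\kappa=N_0^{-\lambda/2}.$$
Let $V_j$ be obtained by multiplying the $k$-th Fourier coefficient of $V$ by $\sigma(k/N_j)$, where $\sigma$ is smooth, even, equal to $1$ on $|\xi|\le1/2$ and supported in $|\xi|\le1$. Then $V_j\to V$ in $C^2$. The difference $V_{j+1}-V_j$ has frequencies in $N_j/2\le|k|\le N_{j+1}$, and
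\begin{equation}\label{LP}
\|V_{j+1}-V_j\|_\infty\le CN_j^{-r}.
\end{equation}
We also set $V_{-1}=0$, $\f_{-1}=\id$, $P_{-1,\omega}=\omega$ and $s_{-1}=1$.

We construct compact sets $\DC=\Omega_0=\Omega_1\supset\Omega_2\supset\cdots$ and, for each $\omega\in\Omega_j$, a KAM torus of $H_{V_j}$ with rotation vector $\omega$, graph $P_{j,\omega}$ and conjugacy $\f_j=\f_{j-1}\circ\psi_j$, such that
\begin{equation}\label{ind}
\begin{gathered}
\|\psi_j-\id\|_{s_j}\le s_jN_j^{-\lambda},\qquad\|D\psi_j-\Id\|_{s_j}\le N_j^{-\lambda},\\
\|\partial_\omega\psi_j-\omega\|_{s_j}\le s_j^{\tau+1}N_j^{-\lambda}.
\end{gathered}
\end{equation}
For $N_0$ large we have $2s_j\le s_{j-1}$. The chain rule then shows that $\f_j$ is an $(s_j,\kappa)$-torus. By \eqref{graphs},
\begin{equation}\label{dP}
\|P_{j,\omega}-P_{j-1,\omega}\|_\infty\le2s_j^{\tau+1}N_j^{-\lambda}.
\end{equation}
For $j=0$ and $j=1$ the tori are given by Lemma \ref{correct} with $\alpha=0$, $E=0$ and $s=2s_j$, as soon as $\|V\|_{C^r}$ is small in terms of $N_0$.

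\smallskip
\emph{Step 2: dependence on the rotation vector.} Suppose that the construction has reached level $j$. We claim that, for $\omega,\omega'\in\Omega_j$,
\begin{equation}\label{lip}
\|P_{j,\omega}-P_{j,\omega'}-(\omega-\omega')\|_\infty\le C\kappa\,|\omega-\omega'| .
\end{equation}
Let $i$ be the largest index in $\{0,\dots,j\}$ such that $|\omega-\omega'|\le s_i^{\tau+1}N_i^{-\lambda/2}$, and let $i=-1$ if there is none. At level $i$ the estimate holds by Lemma \ref{near}, or trivially if $i=-1$. If $i<j$, then by \eqref{dP} the levels $i+1,\dots,j$ move each of the two graphs by at most
$$Cs_{i+1}^{\tau+1}N_{i+1}^{-\lambda}\le C\kappa\,|\omega-\omega'| .$$
This proves \eqref{lip}. For $N_0$ large it implies \eqref{bilip}, and $\kappa\le\kappa_0$.

\smallskip
\emph{Step 3: selection of rotation vectors.} Let $j\ge1$, and put
$$N=N_{j+1},\qquad L=1/s_{j+1}=N^{1+\eta/4},\qquad f=V_{j+1}-V_j,\qquad R=\lfloor N_{j-1}^{\eta/4}\rfloor .$$
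We average $f$ along the tori of level $j-1$ rather than $j$, in order to have a gap between their scale and that of $f$. Indeed, the frequencies of $f$ satisfy $|k|\ge N_j/2\ge R^2/s_{j-1}$.

Let $\rho$ be the radius of $B$. Consider the $O(\log N)$ powers of two $T$ in the interval $[1/(4\rho L),\,L^\tau/\gamma]$. These, as well as $N$, are at most $R^\ell$ with $\ell=\lceil8n/\eta\rceil$. Let $\Omega_{j+1}$ be the set of $\omega\in\Omega_j$ such that, for all these $T$,
\begin{equation}\label{good}
\int_{\T^n}|S_Tf(x,P_{j-1,\omega}(x))|^2\,dx\le R^2s_{j-1}T\,\|f\|_\infty^2 ,
\end{equation}
where $S_T$ refers to the flow of $H_{V_{j-1}}$. This set is compact by \eqref{lip}. Proposition \ref{cancel} and Markov's inequality give
\begin{equation}\label{loss}
|\Omega_j\setminus\Omega_{j+1}|\le C\,\frac{\log N}R\le N_{j-1}^{-\eta/8}.
\end{equation}

\smallskip
\emph{Step 4: the cohomological equation.} Fix $\omega\in\Omega_{j+1}$. Let $W=f\circ\f_{j-1}$, with Fourier coefficients $W_k$, and let $u$ be the solution with zero mean of $\partial_\omega u=\langle W\rangle-W$. We claim that
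\begin{equation}\label{gain}
\|\nabla u\|_{4s_{j+1}}\le s_{j+1}^{\tau+1}N^{-3\lambda/2}.
\end{equation}
The map $\f_{j-1}$ sends the strip of width $1/N$ into the strip of width $2/N$, and $f$ has degree at most $N$. Hence $\|W\|_{1/N}\le CN^n$ and $|W_k|\le CN^ne^{-2\pi|k|/N}$. Since $L/N=N^{\eta/4}$ and $\omega\in\DC$, the modes with $|k|>L$ contribute less than any power of $1/N$ to \eqref{gain}. The other modes contribute at most
$$CL\sum_{0<|k|\le L}\frac{|W_k|}{|k\cdot\omega|}.$$
Following R\"ussmann \cite{Russmann}, we group them into the sets
$$\mathcal K_T=\Big\{k:\ 0<|k|\le L,\ \ \frac1{4T}<|k\cdot\omega|\le\frac1{2T}\Big\},$$
where $T$ ranges over the values of Step 3. The numbers $k\cdot\omega$ with $|k|\le L$ are $\gamma(2L)^{-\tau}$-separated, so $\#\mathcal K_T\le CL^\tau/T$.

On the torus of level $j-1$, the function $S_Tf$ of the angle $\theta$ has Fourier coefficients $W_k\int_0^Te^{2\pi itk\cdot\omega}dt$. For $k\in\mathcal K_T$ the last integral has modulus at least $2T/\pi$. By Parseval's identity and \eqref{good},
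$$T^2\sum_{k\in\mathcal K_T}|W_k|^2\le CR^2s_{j-1}T\,\|f\|_\infty^2 .$$
The Cauchy--Schwarz inequality now yields a bound independent of $T$:
$$\sum_{k\in\mathcal K_T}\frac{|W_k|}{|k\cdot\omega|}\le CL^{\tau/2}R\,s_{j-1}^{1/2}\,\|f\|_\infty .$$
Summing over $T$ and using \eqref{LP}, we find
$$\|\nabla u\|_{4s_{j+1}}\le C(\log N)\,N^{1+\frac{n-1}2-\frac12-r+O(\eta)}=C(\log N)\,N^{-n-2\lambda+O(\eta)} .$$
Since $s_{j+1}^{\tau+1}=N^{-n+O(\eta)}$, this gives \eqref{gain} for $\eta$ small and $N_0$ large.

\smallskip
\emph{Step 5: the next torus.} Apply Lemma \ref{correct} to $\f_j$, with
$$s=2s_{j+1},\qquad V'=V_{j+1},\qquad\omega'=\omega,\qquad\alpha=\nabla(u\circ\psi_j),\qquad E=\langle W\rangle .$$
The map $\psi_j$ sends the strip of width $2s_{j+1}$ into the strip of width $4s_{j+1}$. Thus $\|\alpha\|_s\le2\|\nabla u\|_{4s_{j+1}}$. Since $W\circ\psi_j=f\circ\f_j$, we have
$$\omega\cdot\alpha=\langle W\rangle-f\circ\f_j+(\nabla u\circ\psi_j)\cdot(\partial_\omega\psi_j-\omega).$$
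The term $f\circ\f_j$ therefore cancels, and
$$e=(\nabla u\circ\psi_j)\cdot(\partial_\omega\psi_j-\omega)+\tfrac12Q\alpha\cdot\alpha,\qquad b=Q\alpha .$$
For $\eta$ small, $s_j^{\tau+1}N_j^{-\lambda}\le s_{j+1}^{\tau+1}$. So \eqref{ind} and \eqref{gain} give $\mu\le Cs_{j+1}^{\tau+1}N^{-3\lambda/2}$. For $N_0$ large the lemma applies, and \eqref{psi} implies \eqref{ind} at level $j+1$. The induction is complete.

\smallskip
\emph{Step 6: the limit.} Let $\Omega=\bigcap_j\Omega_j$. By \eqref{loss}, $|B\setminus\Omega|\le\e/2$ if $N_0$ is large. Let $\omega\in\Omega$. From \eqref{ind}, \eqref{graphs} and Cauchy's estimates we get, on the real torus,
$$\|\f_j-\f_{j-1}\|_{C^1}+\|P_{j,\omega}-P_{j-1,\omega}\|_{C^1}\le CN_j^{-\lambda}.$$
Hence $\f_j$ converges in $C^1$ to a diffeomorphism, and $P_{j,\omega}$ converges in $C^1$ to a closed form $P_\omega$. Since $V_j\to V$ in $C^2$, the graph of $P_\omega$ is a KAM torus of $H_V$ with rotation vector $\omega$.

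The union of these tori is compact, because \eqref{lip} passes to the limit. By \eqref{dP} and \eqref{lip}, for each $x$ the map $\omega\mapsto P_\omega(x)$ moves points by at most $C\kappa$ and multiplies distances by at least $1-C\kappa$. Its image has measure at least $(1-C\kappa)^n|\Omega|$ and lies in the $C\kappa$-neighborhood of $B$. For $N_0$ large, Fubini's theorem gives the last assertion.
\end{proof}

Let us compare this with the earlier theorems. In \cite{Salamon,Poschel,Bounemoura} the rotation vectors are selected by an arithmetic condition that does not involve the perturbation. The estimate of $\nabla u$ must then allow the whole of $W$ to sit on the worst small divisor. This gives $N^{n-r+O(\eta)}$ and leads to $r>2n$. Condition \eqref{good} depends on $V$ and gives $N^{n/2-r+O(\eta)}$ instead. This is why Theorem \ref{thmKAM} is compatible with the counterexamples of \cite{CW}. Square-integrability has been used before, for a fixed rotation vector, to refine the regularity at the classical exponent \cite{Herman86,Poschel21}. Here the gain comes from integrating over the rotation vector as well.

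We do not decide the endpoint $r=3n/2$. Theorem \ref{thmdestroy} makes the measure of the surviving tori arbitrarily small, but does not remove all of them. Finally, the results of \cite{Salamon,Poschel,Bounemoura} allow perturbations that depend on the momenta, whereas Theorem \ref{thmKAM} is proved for potentials only. For that larger class, our results show only that the critical exponent is at least $3n/2$.

\appendix
\section{Kolmogorov's scheme for quadratic Hamiltonians}

The following lemma is classical; compare \cite[Theorem 1]{Salamon}. We prove it because we need the precise form of \eqref{psi}. We use R\"ussmann's estimate \cite{Russmann}: if $\omega\in\DC$ and $\langle g\rangle=0$, the solution with zero mean of $\partial_\omega v=g$ satisfies
$$\|v\|_{s-\sigma}\le C(n,\tau,\gamma)\,\sigma^{-\tau}\|g\|_s,\qquad0<\sigma<s\le1 .$$

\begin{Lem}\label{kolm}
There are $c_0,C_0>0$, depending only on $n,\tau,\gamma$, with the following property. Let $\omega\in\DC$ and $0<s\le1$, and let
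$$K(\theta,I)=e(\theta)+(\omega+b(\theta))\cdot I+\tfrac12Q(\theta)I\cdot I$$
be real-analytic, with $Q$ symmetric and $\|Q-\Id\|_s\le1/4$. Suppose that
$$\mu:=\|b\|_s+s^{-\tau-1}\|e\|_s\le c_0s^{\tau+1}.$$
Then $K$ has an analytic invariant Lagrangian graph whose orbits project to the curves $t\mapsto\psi(\theta+t\omega)$. Here $\psi$ is a real-analytic diffeomorphism homotopic to the identity that satisfies \eqref{psi} with $\omega'=\omega$.
\end{Lem}

\begin{proof}
We first describe one step, on a strip of width $w$ with loss $4\sigma$. Assume that $\|Q-\Id\|_w\le1/2$. Put $m=\|b\|_w+\sigma^{-\tau-1}\|e\|_w$, and assume that $d=m\sigma^{-\tau-1}$ is small.

Solve $\partial_\omega u=\langle e\rangle-e$. Choose $\xi\in\R^n$ so that, with $\alpha=\xi+\nabla u$, the function $g=b+Q\alpha$ has zero mean. Then solve $\partial_\omega v=g$, and put $\psi=\id+v$. By the estimates of R\"ussmann and Cauchy,
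$$\|\alpha\|_{w-2\sigma}+\|g\|_{w-2\sigma}\le Cm,\qquad\|v\|_{w-3\sigma}\le Cd\sigma,\qquad\|Dv\|_{w-4\sigma}\le Cd .$$
In particular $\psi$ maps the strip of width $w-4\sigma$ into the strip of width $w-3\sigma$. The symplectic map
$$(\theta,I)\mapsto\big(\psi(\theta),\ \alpha(\psi(\theta))+D\psi(\theta)^{-T}I\big)$$
transforms $K$, up to a constant, into a Hamiltonian of the same form, with
$$e'=\big(b\cdot\alpha+\tfrac12Q\alpha\cdot\alpha\big)\circ\psi,\qquad b'=D\psi^{-1}(g\circ\psi-g),\qquad Q'=D\psi^{-1}(Q\circ\psi)D\psi^{-T}.$$
On the strip of width $w-4\sigma$ we have
$$\|e'\|\le Cm^2,\qquad\|b'\|\le Cmd,\qquad\|Q'-\Id\|\le\|Q-\Id\|_w+Cd .$$

Now iterate, starting from $w=s$, with $\sigma_i=2^{-i-4}s$ for $i\ge0$. The widths decrease to $s/2$. We have $m_0\le C\mu$ and $d_0\le Cc_0$, while $m_{i+1}\le Cm_id_i$ and $d_{i+1}\le Cd_i^2$. If $c_0$ is small, every step is legitimate, and
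$$\sum_im_i\le C\mu,\qquad\sum_id_i\le C\mu s^{-\tau-1}.$$

Let $\psi^{(i)}=\psi_0\circ\dots\circ\psi_i$. The chain rule gives the first two bounds of \eqref{psi} for $\psi^{(i)}$. The third follows from the identity
$$\partial_\omega\psi^{(i)}=(\partial_\omega\psi^{(i-1)})\circ\psi_i+(D\psi^{(i-1)}\circ\psi_i)\,g_i .$$
The composed symplectic maps are affine in $I$. By the same bounds and Cauchy's estimate, their coefficients converge locally uniformly on the strip of width $s/2$. In the limiting coordinates $e=0$ and $b=0$, so the image of $\{I=0\}$ is the required graph.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bounemoura} A.~Bounemoura, Positive measure of KAM tori for finitely differentiable Hamiltonians, \emph{J. \'Ec. polytech. Math.} 7 (2020), 1113--1132.

\bibitem{CW} C.-Q.~Cheng and L.~Wang, Destruction of Lagrangian torus for positive definite Hamiltonian systems, \emph{Geom. Funct. Anal.} 23 (2013), 848--866.

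\bibitem{Chirikov} B.~V.~Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} 52 (1979), 263--379.

\bibitem{FGS} A.~Fathi, A.~Giuliani and A.~Sorrentino, Uniqueness of invariant Lagrangian graphs in a homology or a cohomology class, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 8 (2009), 659--680. Statement numbers refer to arXiv:0801.3568.

\bibitem{Herman83} M.~R.~Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, vol.~1}, Ast\'erisque 103--104 (1983).

\bibitem{Herman86} M.~R.~Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, vol.~2}, Ast\'erisque 144 (1986).

\bibitem{Herman90} M.~R.~Herman, Non existence of Lagrangian graphs, manuscript (1990).

\bibitem{KP} H.~Kesten and G.~C.~Papanicolaou, A limit theorem for stochastic acceleration, \emph{Comm. Math. Phys.} 78 (1980), 19--63.

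\bibitem{MMS} R.~S.~MacKay, J.~D.~Meiss and J.~Stark, Converse KAM theory for symplectic twist maps, \emph{Nonlinearity} 2 (1989), 555--570.

\bibitem{Moser} J.~Moser, On invariant curves of area-preserving mappings of an annulus, \emph{Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1962), 1--20.

\bibitem{Poschel} J.~P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982), 653--696.

\bibitem{Poschel21} J.~P\"oschel, KAM below $C^n$, preprint (2021).

\bibitem{Russmann} H.~R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, in \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Phys. 38, Springer, 1975, 598--624.

\bibitem{Salamon} D.~A.~Salamon, The Kolmogorov--Arnold--Moser theorem, \emph{Math. Phys. Electron. J.} 10 (2004), Paper 3.

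\end{thebibliography}

\end{document}
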